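\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\title{Real Algebraic Models for Conformally Flat Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

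\begin{document}
\maketitle

\begin{abstract}
By a theorem of Garsia, every closed Riemann surface is conformal to a real algebraic surface in Euclidean space. We determine which closed oriented hyperbolic manifolds of dimension $n\ge3$ have the corresponding property, in arbitrary codimension. The answer is arithmetic. The fundamental group must preserve a lattice over the integers of a totally real number field, and each Galois conjugate must be either bounded or again a group of hyperbolic isometries. Thus standard arithmetic manifolds of every dimension are conformally algebraic, while the Weeks manifold is not. The same criterion applies to a larger class of conformally flat manifolds, and shows that bending destroys algebraicity.

\smallskip\noindent
\emph{Key words:} conformally flat manifolds; Nash manifolds; monodromy; harmonic bundles; Shimura varieties

\noindent
\emph{2020 Mathematics Subject Classification:} 53C18; 14P20; 22E40; 14D07
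\end{abstract}

\section{Introduction}\label{intro}

We study which conformally flat manifolds can be described by polynomial equations. A \emph{Nash submanifold} of $\R^N$ is a smooth submanifold which is also a semialgebraic set, for example a connected component of a nonsingular real algebraic set. We call a closed conformal manifold \emph{algebraic} if it is conformally diffeomorphic to a Nash submanifold of some $\R^N$, with its induced metric.

Every closed Riemann surface is algebraic. Garsia showed that it can be embedded conformally in $\R^3$ \cite{Garsia61}, and then that the image can be made algebraic \cite{Garsia62}. In dimension $n\ge3$ the natural counterparts of Riemann surfaces are the conformally flat manifolds, and the counterparts of surfaces of higher genus are the closed hyperbolic manifolds. Nash's theorems provide these with algebraic models as smooth manifolds \cite{Nash52}, and with smooth conformal models in Euclidean space \cite{Nash56}. The problem is whether one model can do both; see \cite{Gromov} for a survey of algebraic questions arising from these theorems. We know of no earlier answer, positive or negative, for any closed hyperbolic manifold of dimension at least three.

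\subsection*{The criterion}

A closed oriented conformally flat $n$-manifold $M$ has a developing map $\tilde M\to S^n$ and a holonomy representation $\pi_1(M)\to\SO^+(n+1,1)$ \cite{Kuiper}. Its image $\Gamma$ is the \emph{holonomy group}.

\begin{Definition}
We call $M$ \emph{essential} if $\Gamma$ is discrete and not virtually abelian, and the fundamental class of $M$ has non-zero image in $H_n(\Gamma;\R)$.
\end{Definition}

Closed hyperbolic manifolds are essential. So is any aspherical $M$ whose holonomy is discrete, faithful and not virtually abelian.

\begin{Definition}\label{TL}
Let $q$ be the quadratic form of $\R^{n,1}$. A subgroup $\Gamma\subset\SO^+(n,1)$ is \emph{totally Lorentzian} if there are a totally real number field $F\subset\R$, an $F$-form $W_F\subset\R^{n,1}$ on which $q$ takes values in $F$, and a $\Gamma$-invariant $\cO_F$-lattice $L\subset W_F$, such that for each embedding $\tau\colon F\to\R$ one of the following holds:
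\begin{enumerate}\itemsep=0pt
\item[(a)] the conjugate form $q^\tau$ is definite;
\item[(b)] $\pm q^\tau$ has signature $(n,1)$, and $\Gamma$ preserves each of its two cones of timelike vectors.
\end{enumerate}
\end{Definition}

Case (b) may occur for several $\tau$, so this is weaker than the usual definition of an arithmetic group of simplest type.

\begin{Theorem}[proven in Sections \ref{construct}--\ref{arith}]\label{main}
A closed, oriented, essential, conformally flat manifold of dimension $n\ge3$ is algebraic if and only if its holonomy group is conjugate to a totally Lorentzian subgroup of $\SO^+(n,1)$. In particular, a closed oriented hyperbolic manifold $\Gamma\backslash\HH^n$ is algebraic if and only if $\Gamma$ is totally Lorentzian.
\end{Theorem}

\begin{Corollary}[proven in Section \ref{examples}]\label{cor}
Let $n\ge3$.
\begin{enumerate}\itemsep=0pt
\item[$1.$] There are algebraic closed hyperbolic $n$-manifolds.
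\item[$2.$] There are closed hyperbolic $n$-manifolds with no algebraic finite cover. For $n=3$ the Weeks manifold is one.
\item[$3.$] A conformally flat structure on a closed oriented hyperbolic $n$-manifold is not algebraic if its holonomy is discrete, faithful and preserves no hyperplane of $\HH^{n+1}$. This applies to all small non-trivial bendings.
\end{enumerate}
\end{Corollary}

\subsection*{Method and earlier work}

The developing map of an algebraic model is usually transcendental, but its logarithmic derivative is algebraic. This derivative is the conformal Cartan connection, which is obtained from the metric by differentiation and algebraic operations. Conversely, the conformal structure can be rebuilt from the connection and a section satisfying an open condition. The problem therefore becomes one of deciding which representations occur as the monodromy of an algebraic flat connection.

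To construct such connections we map $M$ into the real locus of a Shimura variety. Real loci of arithmetic quotients were studied by Shimura \cite{Shimura}, and hyperbolic ones appear in the work of Allcock, Carlson and Toledo \cite{ACT}. The holomorphic conformal structure on quotients of the type IV domain is due to Kobayashi and Ochiai \cite{KO}. These are the closest antecedents of our construction.

For the obstruction we complexify the connection and apply non-abelian Hodge theory \cite{Simpson,Mochizuki06,Mochizuki07}. Exploiting the fact that a Higgs field has abelian image is the method of Sampson, and of Carlson and Toledo \cite{Sampson,CT}. Our additional observation is that the Higgs field is \emph{real} along $M$. This identifies it completely, and produces a variation of Hodge structure. A vanishing theorem in the spirit of Calabi and Vesentini \cite{CV} then makes the monodromy rigid. Integrality follows from a theorem of Esnault and Groechenig \cite{EG}, in the form given by Klevdal and Patrikis \cite{KP}.

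\subsection*{Scope and further questions}

The construction in Section \ref{construct} does not need $M$ to be essential, but the obstruction does. We do not decide which inessential manifolds, such as Schottky manifolds, are algebraic. Nor do we control the codimension of our models, whereas Garsia's surfaces lie in $\R^3$.

\subsection*{Conventions}

Manifolds are connected and $n\ge3$. Nash manifolds are Nash submanifolds of Euclidean spaces, and Nash vector bundles are Nash subbundles of trivial bundles. We use the following facts from \cite[Chapter 8]{BCR}. Smooth maps from a compact Nash manifold to a Nash manifold, and smooth sections of Nash bundles over it, can be $C^1$-approximated by Nash ones. By the Artin--Mazur theorem \cite[Theorem 8.4.4]{BCR}, given finitely many Nash functions on a compact Nash manifold $M$, one can identify $M$ with a component of a nonsingular irreducible real algebraic set on which these functions are polynomials.

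If $Q$ is a non-degenerate symmetric form on $V$, we identify $\Lambda^2V$ with $\so(V)$ by
\[
(a\wedge b)v=Q(a,v)b-Q(b,v)a.
\]

\section{Algebraic metrics and flat bundles}\label{flat}

\subsection*{From metrics to submanifolds}

We first show that it suffices to find a Nash metric in the conformal class. The proof uses the twisted maps of Nash \cite{Nash54}, within a finite-dimensional space of tensors.

\begin{Proposition}\label{embed}
A Nash Riemannian metric $g$ on a compact Nash manifold $M$ is induced by a Nash embedding into a Euclidean space.
\end{Proposition}

\begin{proof}
We may assume that $M\subset(-1,1)^p$ is a component of a nonsingular algebraic set $Z\subset\R^p$, and that $g=\sum a_{ij}\,dx_i\,dx_j$ with polynomial $a_{ij}$. Let $P_1,\dots,P_r$ generate the ideal of $Z$. Choose a polynomial $s$ with $0<s<1$ on $M$ and $s<0$ on the rest of $Z\c [-1,1]^p$, where $\c$ denotes intersection. On the torus with angle coordinates $\psi_0,\dots,\psi_p$ put $x_i=\cos\psi_i$ for $i\ge1$, and
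\[
R_0=\cos^2\psi_0-s(x),\qquad R_l=P_l(x)\quad(1\le l\le r).
\]
The common zero set $M'$ of the $R_l$ is a disjoint union of copies of $M$, and the $dR_l$ span its conormal bundle. The tensor $\sum_l\big(dR_l^2+R_l^2\sum_jd\psi_j^2\big)$ is non-negative and vanishes exactly on $TM'$. Adding a large multiple of it to $\sum a_{ij}\,dx_i\,dx_j$ gives a Riemannian metric $G$ on the torus. The coefficients of $G$ are trigonometric polynomials, and $G$ induces $g$ on each copy of $M$.

It now suffices to show that any metric $G$ with such coefficients is induced by a trigonometric polynomial map. Indeed, applying this to $G-\delta\sum d\psi_j^2$ for small $\delta>0$, and appending the components $\sqrt\delta\,e^{i\psi_j}$, gives an isometric embedding whose restriction to $M$ is Nash.

Choose finitely many integer vectors $v_j$ such that all values of $G$ lie in the interior of the cone spanned by the forms $(v_j\cdot d\psi)^2$. Then $G=\sum c_j(v_j\cdot d\psi)^2$ with positive continuous $c_j$. Approximating the $c_j$, and removing the error by a fixed linear right inverse, we can make them positive trigonometric polynomials. For small $\varepsilon>0$, each $c_j-\varepsilon$ is then a sum of squares of trigonometric polynomials \cite{Dritschel}. These all lie in some space $\mathcal P_k$, the real trigonometric polynomials of degree at most $k$ in each variable. The constant $1$ is the sum of the squares of a basis of $\mathcal P_k$, so it is also a sum of squares of elements of $\mathcal P_k$ whose squares span $\mathcal P_{2k}$. Consequently
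\[
G=\sum_\alpha\phi_\alpha^2\,(v_\alpha\cdot d\psi)^2,\qquad\phi_\alpha\in\mathcal P_k,
\]
where the summands span the space $\mathcal S$ of symmetric tensors with coefficients in $\mathcal P_{2k}$.

For a positive integer $\lambda$, the function $f_\alpha=\lambda^{-1}\phi_\alpha e^{i\lambda v_\alpha\cdot\psi}$ satisfies
\[
|df_\alpha|^2=\phi_\alpha^2\,(v_\alpha\cdot d\psi)^2+\lambda^{-2}d\phi_\alpha^2\in\mathcal S.
\]
For large $\lambda$ there are therefore constants $t_\alpha$ close to $1$ with $G=\sum t_\alpha|df_\alpha|^2$. The required map has components $\sqrt{t_\alpha}f_\alpha$.
\end{proof}

\subsection*{The flat bundle of a conformal structure}

Let $g$ be a metric on $M$, with Levi-Civita connection $\nabla^g$ and Schouten tensor $P$. The tractor bundle \cite{BEG} is $\cT=\R\oplus TM\oplus\R$, with the quadratic form $Q(a,v,b)=2ab+g(v,v)$ and the $Q$-compatible connection
\begin{equation}\label{tractor}
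\nabla_\xi(a,v,b)=\big(\xi a-g(\xi,v),\ \nabla^g_\xi v+aP^\sharp\xi+b\xi,\ \xi b-P(\xi,v)\big).
\end{equation}
When $g$ is conformally flat, $\nabla$ is flat and its monodromy is the holonomy representation. The null section $s=(0,0,1)$ satisfies $g=Q(\nabla s,\nabla s)$. In a flat trivialization over $\tilde M$, the line it spans is the developing map.

\begin{Proposition}\label{holonly}
Let $(M,g)$ be closed and conformally flat. Suppose that, for some Nash structure on $M$, the triple $(\cT,Q,\nabla)$ is smoothly isomorphic to a Nash vector bundle with a Nash quadratic form and a Nash connection. Then $M$ is algebraic.
\end{Proposition}

\begin{proof}
Identify the two bundles. Choose a Nash unit timelike section $t$ such that $s=|w|t+w$ with $w\perp t$. Let $w'\perp t$ be a Nash section $C^1$-close to $w$, and put $s'=|w'|t+w'$. Then $g'=Q(\nabla s',\nabla s')$ is a Nash Riemannian metric, for which $[s']\colon\tilde M\to S^n$ is a conformal developing map.

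The maps $[s]$ and $[s']$ are equivariant under the same representation. For $y\in\tilde M$ let $\varphi(y)$ be the point near $y$ with $[s](\varphi(y))=[s'](y)$. Then $\varphi$ descends to a map of $M$ that is $C^1$-close to the identity. It is therefore a conformal diffeomorphism $(M,g')\to(M,g)$. Now apply Proposition \ref{embed}.
\end{proof}

\section{The construction of algebraic models}\label{construct}

In this section $M$ is any closed oriented conformally flat manifold whose holonomy group $\Gamma\subset\SO^+(n,1)$ is totally Lorentzian. We prove that $M$ is algebraic.

\subsection*{A Shimura variety with a real structure}

Let $\Sigma$ be the set of embeddings of type (b) in Definition \ref{TL}. It contains the identity. Choose signs $\varepsilon_\tau$ so that $\varepsilon_\tau q^\tau$ has signature $(n,1)$ for $\tau\in\Sigma$, and is positive definite otherwise. Choose $a\in\cO_F$ with $\varepsilon_\tau\tau(a)<0$ precisely when $\tau\in\Sigma$. Put
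\[
V'=W_F\oplus Fe,\qquad q'(w+te)=q(w)+at^2,\qquad L'=L\oplus\cO_Fe,
\]
and let $\iota$ be the reflection in $e$. We let $\Gamma$ act on $V'$ fixing $e$. The form $\varepsilon_\tau q'^\tau$ has signature $(n,2)$ for $\tau\in\Sigma$, and is definite otherwise.

For $\tau\in\Sigma$, the set
\[
\big\{[z]\in\mathbb P(V'\otimes_\tau\C):\ q'^\tau(z,z)=0,\ \varepsilon_\tau q'^\tau(z,\bar z)<0\big\}
\]
consists of two copies of a Hermitian symmetric domain. Let $H_\tau$ be one sheet of the hyperboloid $q^\tau(v)=\tau(a)$ in $W_F\otimes_\tau\R$. Embed it in the above set by $v\mapsto[v+ie]$, and let $\cD_\tau$ be the component containing it. Define
\[
H=\prod_{\tau\in\Sigma}H_\tau\subset\cD=\prod_{\tau\in\Sigma}\cD_\tau .
\]
By condition (b), $\Gamma$ preserves $H$, and hence $\cD$. The antiholomorphic involution $\sigma[z]=[\iota\bar z]$ of $\cD$ fixes $H$ pointwise and commutes with $\Gamma$.

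Let $\Lambda$ be the subgroup preserving $\cD$ in a neat principal congruence subgroup of $\SO(L')$. It is normalized by $\Gamma$ and by $\iota$, and $\Phi=\Gamma/(\Gamma\cap\Lambda)$ is finite. The quotient $S=\Lambda\backslash\cD$ is a smooth quasi-projective variety \cite{BB}, and holomorphic maps from algebraic varieties into $S$ are algebraic \cite{Borel}. Therefore $\sigma$ gives $S$ the structure of a variety over $\R$, on which $\Phi$ acts by real automorphisms.

Using the identity embedding of $F$, form the local system
\[
\mathbb V=\Lambda\backslash\big(\cD\times(V'\otimes_F\C)\big)
\]
on $S$. It is $\Phi$-equivariant and carries the flat form $q'$. The involution $\sigma$ lifts to $\mathbb V$ by
\[
(z,v)\mapsto(\sigma z,\iota\bar v).
\]
Over $H$, the vectors fixed by this lift form the space $\R^{n,1}\oplus\R\,ie$. As $a<0$, this space has signature $(n+1,1)$, and $\Gamma$ acts on it through the inclusion $\SO^+(n,1)\subset\SO^+(n+1,1)$.

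\subsection*{Pulling back to $M$}

Let $M_1\to M$ be the regular cover with group $\Phi$. Since $H$ is contractible, there is a smooth equivariant map $\tilde M\to H$. It descends to a $\Phi$-equivariant map $M_1\to S(\R)$.

To make the action free, choose a smooth embedding $j\colon M_1\to\R^N$. Let $E$ be the open subvariety of the affine space of maps $\Phi\to\mathbb A^N$ on which $\Phi$ acts freely. Then $y\mapsto(\phi\mapsto j(\phi^{-1}y))$ is an equivariant map $M_1\to E(\R)$. The quotient $S'=(S\times E)/\Phi$ is a smooth quasi-projective variety over $\R$, and we obtain a smooth map
\[
f\colon M\to S'(\R).
\]
The local system $\mathbb V$ descends to $S'(\C)$, together with its form and its involution. By construction, the pullback under $f$ of its real part is isomorphic to $(\cT,Q,\nabla)$.

By Deligne's theorem \cite{Deligne}, local systems on $S'(\C)$ are equivalent, as a tensor category, to algebraic flat bundles with regular singularities. Hence $\mathbb V$ comes from an algebraic flat bundle with an algebraic quadratic form, and the involution descends these data to $\R$. The real points of $S'$ lie in an affine open subset, so we obtain a Nash bundle, form and connection on the Nash manifold formed by the component of $S'(\R)$ containing $f(M)$.

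Give $M$ a Nash structure \cite{Nash52}, and replace $f$ by a nearby Nash map. Homotopic maps pull back isomorphic flat bundles, so the hypothesis of Proposition \ref{holonly} holds. This proves the ``if'' part of Theorem \ref{main}.

\section{The Hodge structure of an algebraic model}\label{hodge}

\subsection*{Results from Hodge theory}

Let $X$ be a smooth connected quasi-projective complex variety. A Hermitian metric $h$ on a flat bundle over $X$ gives a decomposition
\[
\nabla=D+\theta+\theta^*,
\]
with $D$ unitary and $\theta$ of type $(1,0)$. If $h$ is pluriharmonic, then $D^{0,1}$ is a holomorphic structure, $\theta$ is holomorphic, and
\begin{equation}\label{higgs}
\theta\wedge\theta=0,\qquad D^{1,0}\theta=0.
\end{equation}

By a \emph{Hodge grading} we mean a self-adjoint, trace-free, $D$-parallel endomorphism $Y$, with eigenvalues differing by integers, such that $[Y,\theta]=-\theta$. A pluriharmonic metric together with a Hodge grading is the same thing as a polarized complex variation of Hodge structure, up to a shift of indices. The polarization is the flat Hermitian form equal to $\pm h$, with alternating signs, on the eigenbundles of $Y$.

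We need three known results.

\begin{enumerate}
\item[\bf H1.] An irreducible local system on $X$ has a tame, pure imaginary, pluriharmonic metric, unique up to a positive constant \cite[Part 5]{Mochizuki07}. This class of metrics is preserved by duality, by conjugation of coefficients, and by pullback under a real structure on $X$. It includes the metrics of polarized variations of Hodge structure.

\item[\bf H2.] Let $\mathbb E$ be a polarized real variation of Hodge structure of weight $0$ on $X$. Then $H^1(X,\mathbb E)$ has a real mixed Hodge structure with weights $\ge1$. Moreover, $F^1H^1$ lies in the image of $\mathbf H^1(X,F^1\mathrm{DR})$, where $\mathrm{DR}$ is the holomorphic de Rham complex of $\mathbb E$ with its Hodge filtration. See \cite{Saito}, and \cite{Saito2,SS} for local monodromy that is not assumed quasi-unipotent.

\item[\bf H3.] Let $\rho\colon\pi_1(X)\to\SO(m,\C)$, $m\ge5$, have Zariski dense image, and suppose that $H^1(X,\ad\rho)=0$. Then:
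\begin{enumerate}\itemsep=0pt
\item[(i)] $\rho$ underlies a polarized complex variation of Hodge structure \cite[Chapter 10]{Mochizuki06} (see \cite{Simpson} for projective $X$);
\item[(ii)] the traces of $\rho$ are algebraic integers in a number field.
\end{enumerate}
For (ii), the conjugacy class of $\rho$ is open, so $\rho$ has quasi-unipotent local monodromy by the density theorem of \cite{EK}. The integrality theorem of \cite{KP} then applies.
\end{enumerate}

\begin{Lemma}\label{unique}
An irreducible local system has at most one Hodge grading.
\end{Lemma}

\begin{proof}
By H1, two gradings belong to the same $D$ and $\theta$. Their difference is $D$-parallel and commutes with $\theta$ and $\theta^*$. It is therefore flat, hence scalar, hence zero.
\end{proof}

\subsection*{Complexification}

From here until the end of Section \ref{arith}, $M$ is a compact oriented Nash manifold with a conformally flat Nash metric $g$, and $M$ is essential.

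Apply the Artin--Mazur theorem to the coefficients of $g$ and of its volume form. Then remove from the complexified variety its singular locus and the locus where these tensors degenerate. We obtain a smooth, geometrically connected, quasi-projective variety over $\R$, having $M$ as a component of its real locus, on which $g$ and the volume form are regular and non-degenerate. Let $X$ be its set of complex points, and let $\sigma\colon X\to X$ be complex conjugation.

Formula \eqref{tractor} extends $(\cT,Q,\nabla)$ to a holomorphic bundle with connection on $X$. The connection is flat, since $M$ is Zariski dense. The involution $\sigma$ lifts to a flat antilinear involution $c$ of this bundle, whose fixed set over $M$ is the original real bundle.

Fix $x\in M$. Write $V\cong\R^{n+1,1}$ for the real fibre at $x$, and put $\pi=\pi_1(X,x)$. The monodromy $\rho\colon\pi\to\SO(V_\C)$ restricts on $\pi_1(M)$ to the holonomy representation, and
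\begin{equation}\label{crho}
c\,\rho(\gamma)\,c=\rho(\sigma_*\gamma),\qquad\gamma\in\pi.
\end{equation}

The discrete non-elementary group $\Gamma$ preserves a smallest totally geodesic subspace $\HH^k\subset\HH^{n+1}$, on which it acts properly and with Zariski dense image \cite{CG}. Since $H_n(\Gamma;\R)\ne0$, we have $k\ge n$, and if $k=n$ then the action is cocompact. So the Zariski closure of $\Gamma$ contains a conjugate of $\SO^+(n,1)$. The subalgebra $\so(n+1,\C)$ is maximal in $\so(n+2,\C)$. Hence either $\rho(\pi)$ is Zariski dense in $\SO(V_\C)$, or $\rho$ is the orthogonal sum of two irreducible representations, of dimensions $n+1$ and $1$.

On each irreducible summand take the metric of H1, scaled so that it agrees with its dual under $Q$. Call the resulting metric $h$. Then
\[
h(v,w)=Q(v,\kappa w)
\]
for an antilinear involution $\kappa$. Both $Q$ and $\kappa$ are $D$-parallel, and $\theta$ takes values in $\so(\cT)$. By the uniqueness in H1, $c$ preserves $h$ up to conjugation, and so commutes with $\kappa$.

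Since $c$ is antilinear and $\sigma$ is antiholomorphic, it follows that $c\,\theta(\xi)\,c=\theta(\sigma_*\xi)$ for real tangent vectors $\xi$ of $X$. In particular,
\begin{equation}\label{real}
\theta(\xi)\ \text{is real for every }\xi\in TM.
\end{equation}
Along $M$, the involution $J=c\kappa$ is the reflection in a unit timelike section $u$, which we may view as an equivariant map $u\colon\tilde M\to\HH^{n+1}$. As $Du=0$, we have
\begin{equation}\label{du}
\nabla_\xi u=\big(\theta(\xi)+\theta(\xi)^*\big)u.
\end{equation}

\subsection*{The Higgs field}

For a null line $\ell$, write $\mathfrak n(\ell)=\ell\wedge\ell^\perp$. In $\so(n+1,1)$ this is the algebra of translations of $\R^n=S^n\setminus\{\ell\}$.

\begin{Lemma}\label{abelian}
Every $n$-dimensional abelian subalgebra $\mathfrak a\subset\so(n+1,1)$ is of the form $\mathfrak n(\ell)$.
\end{Lemma}

\begin{proof}
The corresponding group fixes a point of $\HH^{n+1}$ or of its boundary. In the first case $\dim\mathfrak a\le\lfloor(n+1)/2\rfloor<n$, which is impossible. So $\mathfrak a$ consists of infinitesimal similarities of $\R^n$.

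If some element has non-zero dilation part, it has a unique zero, which is fixed by all of $\mathfrak a$. Then $\dim\mathfrak a\le1+\lfloor n/2\rfloor<n$, again impossible. So $\mathfrak a$ is Euclidean.

Let the rotational parts of $\mathfrak a$ have a common fixed space of dimension $n-2k$. They span a space of dimension at most $k$, and the translations in $\mathfrak a$ lie in their fixed space. Thus $n\le k+(n-2k)$, and $k=0$.
\end{proof}

\begin{Proposition}\label{theta}
Outside a proper analytic subset of $X$, the map $\theta\colon T^{1,0}X\to\so(\cT)$ is injective, with image $\mathfrak n(\ell)$ for a holomorphic null line subbundle $\ell\subset\cT$. This subbundle is $D$-parallel.
\end{Proposition}

\begin{proof}
Since $M$ is essential, some closed $\Gamma$-invariant $n$-form on $\HH^{n+1}$ pulls back under $u$ to a form with non-zero integral over $M$. So $du$ is injective over a non-empty open subset of $M$. By \eqref{du}, $\theta$ is injective there too. By \eqref{higgs}, \eqref{real} and Lemma \ref{abelian}, its image there has the form $\mathfrak n(\ell)$, with $\ell$ real.

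To have image contained in some $\mathfrak n(\ell)$ is a closed algebraic condition. An open subset of $M$ is a set of uniqueness for holomorphic functions on $X$, so this condition holds everywhere. The first assertion follows. Let $X^\circ$ be the set where $\theta$ is injective.

Locally on $X^\circ$, write $\theta=s\wedge w$. Here $s$ spans $\ell$, and $w$ is an $\ell^\perp$-valued $(1,0)$-form inducing an isomorphism $w_0\colon T^{1,0}X\to\ell^\perp/\ell$. Since $Q(s,s)=0$, the form $\beta=D^{1,0}s\bmod\ell$ also takes values in $\ell^\perp/\ell$. Reducing the equation $D^{1,0}\theta=0$ modulo $\ell\wedge\cT$ gives
\[
\beta(\xi)\wedge w_0(\eta)-\beta(\eta)\wedge w_0(\xi)=0.
\]
That is, the endomorphism $B=\beta w_0^{-1}$ satisfies $Ba\wedge b+a\wedge Bb=0$ for all $a$ and $b$. The representation of $\mathfrak{gl}(n,\C)$ on $\Lambda^2\C^n$ is faithful for $n\ge3$, so $B=0$. Hence $D^{1,0}$ preserves $\ell$. So does $D^{0,1}$, because $\ell$ is holomorphic.
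\end{proof}

\begin{Proposition}\label{vhs}
The representation $\rho$ has Zariski dense image in $\SO(V_\C)$. It underlies a polarized real variation of Hodge structure of weight $0$, with Hodge numbers $(1,n,1)$.
\end{Proposition}

\begin{proof}
If $\rho$ had a one-dimensional summand, then $\theta$, being skew, would annihilate it. This summand would be non-null. But the common kernel of $\mathfrak n(\ell)$ is the null line $\ell$. So $\rho(\pi)$ is Zariski dense.

On $X^\circ$ put $\ell'=\kappa\ell$ and $U=(\ell\oplus\ell')^\perp$. The decomposition $\cT=\ell'\oplus U\oplus\ell$ is $h$-orthogonal and $D$-parallel. The Higgs field maps $\ell'$ to $U$, maps $U$ to $\ell$, and annihilates $\ell$. So the operator $Y$ with eigenvalues $1,0,-1$ on these summands is a Hodge grading. It is holomorphic and bounded, and therefore extends to $X$.

Both $Q$ and the polarization $Q(v,\kappa(-1)^Yw)$ are flat. Hence $c'=\kappa(-1)^Y$ is a flat antilinear involution. It interchanges $\ell$ and $\ell'$, and is the required real structure.
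\end{proof}

\subsection*{The reflection}

We now take the base point $x$ in $M\cap X^\circ$. The fibre $V_\C$ has two real structures, $c$ and $c'$.

\begin{Proposition}\label{reflection}
The map $\iota=cc'$ is the reflection in a unit spacelike vector $e\in V$, and
\begin{equation}\label{iota}
\iota\,\rho(\gamma)\,\iota=\rho(\sigma_*\gamma),\qquad\gamma\in\pi.
\end{equation}
The group $\Gamma$ preserves $W=e^\perp\cong\R^{n,1}$, and acts on the corresponding hyperplane as a cocompact lattice.
\end{Proposition}

\begin{proof}
We have $\iota=J(-1)^Y$. At $x$ the line $\ell$ is real by \eqref{real}, so $\ell\oplus\ell'=\ell\oplus J\ell$ is the complexification of a Lorentzian plane containing $u$. Let $e$ be a unit vector of this plane orthogonal to $u$. Then $\iota$ fixes $u$ and $U$, and $\iota e=-e$.

Equation \eqref{iota} follows from \eqref{crho}, because $c'$ commutes with $\rho$. As $\sigma$ fixes $M$ pointwise, $\Gamma$ commutes with $\iota$. It therefore preserves $W$, and we are in the case $k=n$ above.
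\end{proof}

\section{Rigidity and arithmetic}\label{arith}

\subsection*{A vanishing theorem}

\begin{Proposition}\label{vanish}
We have $H^1(X,\ad\rho)=0$.
\end{Proposition}

\begin{proof}
The local system $\ad\rho$ is a polarized real variation of Hodge structure of weight $0$. Its Hodge decomposition is $\fg^1\oplus\fg^0\oplus\fg^{-1}$, with $\fg^{-1}=\mathfrak n(\ell)$ and fibre $\fg^0\cong\mathfrak{co}(n,\C)$. Over $X^\circ$, the Higgs field identifies $T^{1,0}X$ with $\fg^{-1}$.

Only two graded pieces of $F^1\mathrm{DR}$ have non-zero terms in degrees $0$ or $1$. Over $X^\circ$ they begin with the Spencer complexes
\begin{gather*}
\fg^1\longrightarrow\Hom(\fg^{-1},\fg^0)\longrightarrow\Hom(\Lambda^2\fg^{-1},\fg^{-1}),\\
0\longrightarrow\Hom(\fg^{-1},\fg^1)\longrightarrow\Hom(\Lambda^2\fg^{-1},\fg^0).
\end{gather*}
The first prolongation of $\mathfrak{co}(n)$ is $\fg^1$, and its second prolongation vanishes for $n\ge3$ \cite[Chapter I]{Kobayashi}. This says that both complexes are exact in degrees $0$ and $1$. So $F^1\mathrm{DR}$ has no cohomology sheaves in these degrees over $X^\circ$, and
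\[
\mathbf H^1(X^\circ,F^1\mathrm{DR})=0.
\]

By H2, every class in $F^1H^1(X,\ad\rho)$ therefore restricts to zero on $X^\circ$. Restriction is injective on $H^1$, because $\pi_1(X^\circ)\to\pi_1(X)$ is surjective. Thus $F^1H^1=0$, and the Hodge numbers $h^{p,q}$ of $H^1$ vanish for $p\ge1$. The mixed Hodge structure is real, so they also vanish for $q\ge1$. Since all weights $p+q$ are at least $1$, we conclude that $H^1=0$.
\end{proof}

\subsection*{The field of definition}

By H3(ii), the traces of $\rho$ are integers of a number field $F$, which we take to be the field they generate. The hypotheses of H3 are invariant under automorphisms of $\C$. So by H3(i) each Galois conjugate of $\rho$ preserves a non-degenerate Hermitian form. It also preserves a symmetric bilinear form, and hence has real traces. Therefore $F$ is totally real.

\begin{Lemma}\label{Fform}
There is a $\pi$-invariant $F$-form $V_F\subset V_\C$ which contains $e$, on which $Q$ is $F$-valued, and which contains a $\pi$-invariant $\cO_F$-lattice.
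\end{Lemma}

\begin{proof}
As $\rho$ is irreducible, the $F$-span $A$ of $\rho(\pi)$ is a central simple $F$-algebra with $A\otimes_F\C=\End(V_\C)$. The $\cO_F$-span of $\rho(\pi)$ is an order in $A$ \cite{Bass}.

By \eqref{iota}, conjugation by $\iota$ preserves $A$. The Skolem--Noether theorem gives $\iota\in\C^\times A$. Since $\tr\iota=n$ is a non-zero element of $F$, in fact $\iota\in A$. So $A$ contains the orthogonal projection $p=(1-\iota)/2$ onto $\C e$.

Then $V_F=Ae$ is an $F$-form of $V_\C$, and applying the order to $e$ gives an invariant lattice. Finally, $A$ is stable under the $Q$-adjoint $b\mapsto b^{\mathrm t}$, and $pAp=Fp$. Hence $Q(be,b'e)=Q(e,pb^{\mathrm t}b'pe)\in F$ for $b,b'\in A$.
\end{proof}

The space $V_F\cap e^\perp$ is a $\Gamma$-invariant $F$-form of $W_\C$, and contains a $\Gamma$-invariant lattice. Since $\Gamma$ acts irreducibly on $W_\C$, its invariant real forms are the scalar multiples of $W$. As $Q$ is real on $V_F$, it follows that $V_F\cap e^\perp$ lies in $W$ or in $iW$. Multiplying by $i$ if necessary, we obtain a $\Gamma$-invariant $F$-form $W_F\subset W$, with an invariant lattice, on which $q=Q|_W$ is $F$-valued. This operation changes the quadratic form by at most a sign, which affects neither (a) nor (b) of Definition \ref{TL}.

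\subsection*{The conjugate forms}

Write $\gamma e=\epsilon(\gamma)e$ for $\gamma\in\Gamma$, where $\epsilon(\gamma)=\pm1$.

\begin{Proposition}\label{signature}
For every embedding $\tau\colon F\to\R$, the form $q^\tau$ is either definite or, up to sign, of signature $(n,1)$. In the latter case, each $\epsilon(\gamma)\gamma$ with $\gamma\in\Gamma$ preserves both timelike cones.
\end{Proposition}

\begin{proof}
Let $\rho^\tau$ be the representation on $V_\tau=V_F\otimes_\tau\C$, and put $W_\tau=e^\perp\subset V_\tau$. By H3(i), $\rho^\tau$ has a Hodge grading $Y$. By irreducibility, its polarization is a real multiple of the Hermitian form $K(v,w)=Q^\tau(v,\bar w)$. Thus $K$ is definite on each eigenspace of $Y$, and distinct eigenspaces are $K$-orthogonal.

Pulling back by $\sigma$ interchanges the types $(1,0)$ and $(0,1)$. So $-\sigma^*Y$ is a Hodge grading on the pulled-back local system, which \eqref{iota} identifies with the original one. Likewise $-\overline Y$ is a Hodge grading. Trivialize the local system over $\tilde M$. Lemma \ref{unique} gives
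\begin{equation}\label{anti}
\iota\,Y_y\,\iota=-Y_y=\overline{Y_y},\qquad y\in\tilde M.
\end{equation}

If $Y=0$, then $Q^\tau$ is definite. Otherwise let $V^+_y$, $V^0_y$ and $V^-_y$ be the sums of the eigenspaces of $Y_y$ with positive, zero and negative eigenvalue. By \eqref{anti}, $\iota$ preserves $V^0_y$ and interchanges $V^+_y$ with $V^-_y$. So $\iota-1$ is injective on $V^+_y$. But $\iota-1$ has rank one. Hence $V^+_y$ is a line, and there is a unique $w_y\in W_\tau$ with
\[
V^\pm_y=\C\,(w_y\pm e).
\]
In particular $e\in V^+_y\oplus V^-_y$. It follows that
\[
W_\tau=V^0_y\oplus\C w_y,
\]
a $K$-orthogonal sum in which $K$ is definite on the $n$-dimensional space $V^0_y$. This proves the assertion about the signature.

By \eqref{anti}, $\overline{V^+_y}=V^-_y$. Hence $w_y=iv_y$ with $v_y$ real. If $q^\tau$ is indefinite, then $v_y$ is timelike. It depends continuously on $y$, so all the $v_y$ lie in one cone. For a deck transformation taking $y$ to $y'$, with holonomy $\gamma$, we have $V^+_{y'}=\gamma V^+_y$. Therefore $v_{y'}=\epsilon(\gamma)\gamma v_y$, and $\epsilon(\gamma)\gamma$ preserves that cone.
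\end{proof}

Apply the proposition to the identity embedding. There $\Gamma\subset\SO^+(n+1,1)$ itself preserves both cones, so $\epsilon=1$. Thus $\Gamma$ fixes $e$ and lies in $\SO^+(W)$. The proposition now says that $\Gamma$ is totally Lorentzian. The induced metric of a Nash submanifold is Nash, so this completes the proof of Theorem \ref{main}.

\section{Examples}\label{examples}

We prove the three parts of Corollary \ref{cor} in turn.

\subsection*{Arithmetic manifolds}

Let $F\ne\mathbb Q$ be totally real. Let $q$ be a form over $F$ of signature $(n,1)$ whose other conjugates are definite, such as $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$. Any torsion-free subgroup $\Gamma$ of finite index in $\SO^+(q,\cO_F)$ is a cocompact lattice, and is plainly totally Lorentzian. So $\Gamma\backslash\HH^n$ is algebraic, which proves (1).

\subsection*{Hyperbolic manifolds without algebraic covers}

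All traces of a totally Lorentzian group are totally real algebraic integers. Each of the two properties, integrality and total reality, can fail.

In every dimension there are closed hyperbolic manifolds that are quasi-arithmetic but not arithmetic \cite{BT,Thomson}. A quasi-arithmetic lattice whose adjoint traces are all integral is arithmetic. Both quasi-arithmeticity and arithmeticity are commensurability invariants, so no finite cover of these manifolds is algebraic. (A non-orientable algebraic cover would have an algebraic orientation cover, by Proposition \ref{embed}, since finite covers of Nash manifolds are Nash.)

Now let $M$ be a closed oriented hyperbolic $3$-manifold whose invariant trace field $k$ is cubic. The Weeks manifold is an example \cite{MR}. The field $k$ has one real place and one complex place. Choose $\gamma\in\pi_1(M)$ with a lift to $\mathrm{SL}(2,\C)$ whose trace $t$ lies in $k\setminus\mathbb Q$. The trace of $\gamma$ in $\SO^+(3,1)$ is
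\[
|t|^2=N_{k/\mathbb Q}(t)/t',
\]
where $t'$ is the real conjugate of $t$. This number generates a field isomorphic to $k$, so it is not totally real. Hence $M$ is not algebraic. As $k$ is a commensurability invariant, neither is any finite cover. This proves (2).

\subsection*{Bending}

A conformally flat structure on a closed hyperbolic manifold with discrete faithful holonomy is essential. By Theorem \ref{main}, it can be algebraic only if its holonomy preserves a hyperplane of $\HH^{n+1}$. Small non-trivial bendings along a totally geodesic hypersurface have discrete faithful holonomy and preserve no hyperplane \cite{JM}. This proves (3).

\end{document}
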